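\documentclass[11pt]{amsart}

\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Counting measures in higher rank]{Exponential genericity for counting measures in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}


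\begin{abstract}
We prove that a proper algebraic subvariety contains an exponentially small proportion of a large sphere in any Cayley graph of an arithmetic group which is cocompact or has real rank at most two. The same holds for finitely generated Zariski dense subgroups of such groups. No combing and no action on a hyperbolic space is used. In particular, for every finite generating set of $\SL_3(\Z)$, an exponentially generic matrix has irreducible characteristic polynomial.
\end{abstract}

\maketitle

\section{Introduction}

This paper describes an element drawn uniformly from a large sphere in a Cayley graph of an arithmetic group. We show that it avoids any given proper subvariety, with exponentially small probability of failure. The generating set is arbitrary, and the groups include $\SL_3(\Z)$ and all cocompact irreducible lattices of higher rank.

\subsection*{Motivation}

One can sample from a finitely generated group by running a random walk, or by using the \emph{counting measure}, which is uniform on a sphere of the word metric. The second model has no built-in independence, and a basic problem is to decide when it behaves like the first.

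In the presence of negative curvature much is known. Gekhtman, Taylor and Tiozzo proved that loxodromic elements are generic for nonelementary actions of hyperbolic groups \cite{GTT1}, and then obtained central limit theorems for groups with a thick geodesic combing \cite{GTT2}. Cantrell and Sert \cite{CS} proved limit theorems for linear representations of hyperbolic groups. Yang \cite{Yang} proved exponential genericity of contracting elements. For arbitrary generating sets of acylindrically hyperbolic groups, genericity of Morse elements is due to Choi \cite{Choi}, and exponential genericity to Ding and Yang \cite{DY}.

None of this applies to an irreducible lattice of higher rank. Such a group is not acylindrically hyperbolic, and if the ambient Lie group is simple then all its actions on hyperbolic spaces are elementary \cite{Hae}. Other ways of sampling from these groups are well understood. Rivin \cite{Riv} showed that a random walk on $\SL_d(\Z)$ typically produces an irreducible characteristic polynomial, Aoun \cite{Aoun} studied the escape of random walks from subvarieties, and Gorodnik and Nevo \cite{GN} treated balls for a matrix norm. We know of no corresponding result for the word metric, even for $\SL_3(\Z)$ with the elementary matrices as generators.

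\subsection*{Main results}

Let $\G\subset \SL_d$ be a connected semisimple algebraic group over $\Q$ which is \emph{almost $\Q$-simple}, meaning that its proper normal $\Q$-subgroups are finite. We assume throughout that at least one of the following holds:
\begin{enumerate}
\item[(a)] $\G$ is $\Q$-anisotropic, that is, $\G(\Z)$ is cocompact in $\G(\R)$;
\item[(b)] $\G(\R)$ has real rank at most $2$.
\end{enumerate}
Let $\Gamma\le\G(\Z)$ be finitely generated and Zariski dense in $\G$. It need not have finite index. Fix \emph{any} finite symmetric generating set $S$ of $\Gamma$, and let $S_n$ be the sphere of radius $n$ in the word metric.

\begin{theorem}\label{T:main}
For each $D$ there are $C,c>0$ with the following property. If $f$ is a complex polynomial of degree at most $D$ in the matrix entries which does not vanish identically on $\G$, then for all $n$
\[
\frac{\#\{g\in S_n \ :\ f(g)=0\}}{\#S_n}\le Ce^{-cn}.
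\]
\end{theorem}

The proof goes through a uniform growth gap for subgroups. Let $h=\lim\frac1n\log\#S_n$.

\begin{theorem}\label{T:gap}
There are $C,c>0$ such that, for every subgroup $\Lambda\le\Gamma$ which is not Zariski dense, every $x\in\Gamma$ and every $n$,
\[
\#(x\Lambda\cap S_n)\le Ce^{(h-c)n}.
\]
\end{theorem}

Both statements pass to balls by summation. Simplicity cannot be dropped: embed $F_2\times F_3$ in $\SL_2(\Z)\times\SL_2(\Z)$ and generate it by free bases of the factors. Then $\{1\}\times F_3$ occupies a definite proportion of every sphere.

The method does not reach $\SL_d(\Z)$ for $d\ge4$. In the non-cocompact case it relies on Lemma \ref{L:parabolic}, which needs rank at most two. We also make no claim about a central limit theorem.

\subsection*{Applications}

Call a property \emph{exponentially generic} if the proportion of $S_n$ on which it fails is $O(e^{-cn})$ for some $c>0$, and similarly for pairs in $S_n\times S_n$. The proofs of the following statements are in Section \ref{S:apps}.

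\subsubsection*{Integer matrices}
The first is the counting version of Rivin's theorem in dimension three.

\begin{theorem}\label{T:SL3}
For every finite symmetric generating set of $\SL_3(\Z)$, or of a Zariski dense subgroup of it, having characteristic polynomial irreducible over $\Q$ is exponentially generic.
\end{theorem}

\subsubsection*{Lattices of higher rank}
Write $\tau(g)$ for the translation length of $g$ on the symmetric space. The linear bound below is a counterpart of the positivity of the drift in \cite{GTT2}.

\begin{theorem}\label{T:lattices}
Let $\Gamma$ be an irreducible lattice in a connected semisimple Lie group with trivial center, no compact factors and real rank at least two. Suppose that $\Gamma$ is cocompact or that the rank equals two. For every finite symmetric generating set there is $\epsilon>0$ such that an exponentially generic $g\in S_n$ is regular semisimple and satisfies $\tau(g)\ge\epsilon n$.
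\end{theorem}

\subsubsection*{Pairs of elements}
Antol\'in, Martino and Ventura \cite{AMV} conjectured that commuting pairs have density zero in the balls of any finitely generated group which is not virtually abelian. For our groups we obtain a stronger statement.

\begin{theorem}\label{T:pairs}
In the setting of Theorem \ref{T:main}, an exponentially generic pair of elements generates a Zariski dense subgroup of $\G$.
\end{theorem}

\subsection*{From Poincar\'e series to exponential decay}

The argument has four steps.

\begin{enumerate}
\item We multiply elements of a set $X\subset\Gamma$, inserting bounded \emph{markers} between them. All junctions of the product then lie near one flat of the symmetric space. If the elements of $X$ keep a suitable integer vector short, the weight components of that vector locate each junction in the flat. The product map then has small fibers, which bounds the Poincar\'e series of $X$ at the exponent $h$.

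\item Suppose that a coset $x\Lambda$ has almost full growth. Along geodesics to its elements, short loops in the Schreier graph generate algebras which stabilize over a long range of scales. These supply short integer vectors, and an entropy count contradicts (1). This gives a stretched exponential form of Theorem \ref{T:gap}.

\item An induction on dimension passes from cosets to subvarieties.

\item By (3), most elements of a large sphere expand any given real vector. A negative moment at one fixed radius turns this into exponential decay.
\end{enumerate}

Several ingredients have precedents. Markers come from Abels--Margulis--Soifer \cite{AMS}, Benoist \cite{Ben} and Quint \cite{Qui}. Bounding a Poincar\'e series by forming free products is an idea of Dal'Bo--Otal--Peign\'e \cite{DOP}. Step (3) is in the spirit of Larsen--Pink \cite{LP}. Step (4) uses integrality as in Bourgain--Gamburd \cite{BG}, and a contracted function as in Eskin--Margulis \cite{EM}. The new points are the location of the junctions in (1) and the argument in (2).

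\section{Background}

Constants $C,c>0$ may change from line to line. They depend only on $\G$, $\Gamma$, $S$ and on finitely many fixed representations.

\subsection{The word metric}

Write $|g|$ for word length and $B_n$ for the ball of radius $n$. We have $h>0$ by the Tits alternative, and $\#S_n\ge e^{hn}$ by submultiplicativity. For $X\subseteq\Gamma$ put
\[
\mc P(X)=\sum_{g\in X}e^{-h|g|}.
\]
Choose a geodesic word for each $g\in\Gamma$. Let $g_{[i,j]}$ be the product of its letters numbered $i+1,\dots,j$, so that $|g_{[i,j]}|=j-i$.

\subsection{Flags}

We use the standard structure theory, as in \cite[Chapter 6]{BQ}. Let $G=\G(\R)$, with Lie algebra $\mf g$, maximal compact subgroup $K$ and Cartan subspace $\mf a$. The real rank $r=\dim\mf a$ is positive, since $\Gamma$ is infinite and discrete. The centralizer of $\mf a$ is $M\exp\mf a$ with $M\le K$.

Choose positive restricted roots. Let $\mf n$ be the sum of the negative root spaces and $U=\exp\mf n$. The algebra $\mf n$ is generated by the spaces $\mf g_{-\beta}$ with $\beta$ simple. Fix a compact neighborhood $U_1$ of the identity in $U$ which is normalized by $M$.

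Every real representation $V$ carries a $K$-invariant Euclidean norm for which the restricted weight spaces $V_\chi$ are orthogonal. We write $v_\chi$ for the components of a vector and $\|g\|_V$ for the operator norm.

A \emph{flag} is a minimal parabolic subgroup of $G$. The group $K$ acts transitively on flags. Let $\zeta_*=M\exp(\mf a)U$ and let $\xi_*$ be the opposite flag. A pair of flags is \emph{transverse} if it lies in the orbit of $(\zeta_*,\xi_*)$, whose stabilizer is $M\exp\mf a$. The flags transverse to $k\zeta_*$ are the $ku\xi_*$ with $u\in U$.

Let $W$ be the irreducible representation generated by the line $\bigwedge^{\dim\mf n}\mf n$ in $\bigwedge^{\dim\mf n}\mf g$. Through its nilradical and the Killing form, each flag $\xi$ determines unit vectors $e_\xi\in W$ and $\phi_\xi\in W^*$, up to sign. The continuous function $\langle\zeta,\xi\rangle=|\phi_\zeta(e_\xi)|$ is positive exactly on transverse pairs, and
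\begin{equation}\label{E:transverse}
\langle\zeta,g\xi\rangle=\frac{\|\phi_\zeta\circ g\|}{\|ge_\xi\|}\,\langle g^{-1}\zeta,\xi\rangle .
\end{equation}

Being Zariski dense, $\Gamma$ contains a loxodromic element $\alpha$ \cite[Chapter 6]{BQ}. This means that $\alpha$ fixes transverse flags $\alpha^-,\alpha^+$, and that $\alpha^{\pm q}\to\alpha^\pm$ as $q\to\infty$, uniformly on compact sets of flags transverse to $\alpha^\mp$.

\subsection{Rational structures}\label{S:rational}

The group $\Gamma$ preserves the lattice $\mf g_\Z=\mf g\cap M_d(\Z)$, and the Lie algebra $\mf g_\Q$ is simple. The representations defined over $\Q$ that we use are subspaces of tensor constructions on $\mf g$ or on $\R^d$. They carry lattices preserved by $\Gamma$ and by $\mf g_\Z$, whose elements we call \emph{integer vectors}. A nontrivial one has finite kernel, so for $R\ge1$
\begin{equation}\label{E:few}
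\#\{g\in\Gamma\ :\ \|g\|_V\le R\}\le CR^C .
\end{equation}

A rational subspace has \emph{size} at most $R$ if it is spanned by integer vectors of norm at most $R$. By Cramer's rule, the kernel of an integer matrix with entries at most $R$ has size at most $CR^C$, and the nonzero singular values of the matrix are at least $cR^{-C}$. Thus sizes grow at most polynomially under intersections, under normalizers in $\mf g$, and under the orthogonal complement $\perp$ for the Killing form.

We need three facts about algebraic groups.

\begin{enumerate}
\item[(F1)] If $\mf h$ is the Lie algebra of an algebraic subgroup of $\G$, then $\mf h\cap\mf h^\perp$ is the Lie algebra of its unipotent radical. In case (a), $\G$ has no nontrivial unipotent $\Q$-subgroup.

\item[(F2)] Start with a nontrivial unipotent $\Q$-subgroup, and repeatedly replace it by the unipotent radical of its normalizer. This increasing sequence ends at the unipotent radical of a proper parabolic $\Q$-subgroup \cite{BT}.

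\item[(F3)] Finite subgroups of $\Gamma$ have bounded order. An infinite subgroup which is not Zariski dense preserves a proper nonzero subspace of $\mf g_\Q$, namely the Lie algebra of its Zariski closure.
\end{enumerate}

\section{Pinned vectors}

For a vector $v$, a flag $\zeta=k\zeta_*$ with $k\in K$, and a weight $\chi$, set
\[
\|v\|_{\zeta,\chi}=\sup_{u\in U_1}\|(u^{-1}k^{-1}v)_\chi\| .
\]
This seminorm does not depend on the choice of $k$.

\begin{definition}
The vector $v$ is \emph{$T$-pinned at $\zeta$} if $\|v\|\le e^T$ and the weights $\chi$ with $\|v\|_{\zeta,\chi}\ge e^{-T}$ span $\mf a^*$.
\end{definition}

We show that two kinds of integer vectors have this property. Call an integer vector $v$ \emph{reductive} if $\mf h=\{Y\in\mf g: Yv=0\}$ satisfies $\mf h\ne\mf g$ and $\mf h\cap\mf h^\perp=0$.

\begin{lemma}\label{L:reductive}
If $v$ is reductive, $T\ge1$ and $\|v\|\le e^T$, then $v$ is $CT$-pinned at every flag.
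\end{lemma}

\begin{proof}
Let $\zeta=k\zeta_*$, and suppose that the weights with $\|v\|_{\zeta,\chi}\ge\eta$ do not span. We show that $\eta\ge e^{-CT}$.

Choose a unit vector $a\in\mf a$ killed by these weights. It can be taken from a finite list depending only on the representation. For $u\in U_1$ we have $\|a\cdot u^{-1}k^{-1}v\|\le C\eta$, hence
\[
\|(\Ad(u)a)\cdot k^{-1}v\|\le C\eta .
\]
The span of $\Ad(U_1)a$ is invariant under $\mf n$. Pick a simple root $\beta$ with $\beta(a)\neq0$. The span contains $[\mf g_{-\beta},a]=\mf g_{-\beta}$, and therefore the ideal $\mf u_\beta$ of $\mf n$ generated by $\mf g_{-\beta}$. This ideal is the nilradical of a proper parabolic subalgebra. Put $\mf u=\Ad(k)\mf u_\beta$, and let $\mf p=\mf u^\perp$ be the corresponding parabolic subalgebra. Then $\|Yv\|\le C\eta\|Y\|$ for all $Y\in\mf u$.

The map $Y\mapsto Yv$ is an integer matrix with kernel $\mf h$. The bound on its singular values gives
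\[
\dist(Y,\mf h)\le \eta e^{CT}\|Y\|\qquad\text{for all }Y\in\mf u .
\]
The space $\mf m=\mf h^\perp$ is spanned by integer vectors $Z_i$ of norm at most $e^{CT}$. Pairing them with $\mf u$ shows that $\dist(Z_i,\mf p)\le\eta e^{CT}$. Since $\mf p$ is a subalgebra, a bound of the same form holds for the brackets $[Z_i,Z_j]$.

Now $\mf g=\mf h\oplus\mf m$ and $[\mf h,\mf m]\subseteq\mf m$, so $\mf m+[\mf m,\mf m]$ is an ideal. It is rational and nonzero, so it equals $\mf g$. Thus $\mf g$ has a basis of integer vectors of norm at most $e^{CT}$, all within $\eta e^{CT}$ of the proper subspace $\mf p$. The determinant of this basis is at least $c$ and at most $\eta e^{CT}$, which proves the claim.
\end{proof}

Next let $\mf u$ be the nilradical of a proper rational parabolic subalgebra. A generator $v$ of $\bigwedge^{\dim\mf u}(\mf u\cap\mf g_\Z)$ is called a \emph{parabolic vector}. We regard it as an element of the subrepresentation $V_v$ which it generates. This representation is irreducible and defined over $\Q$, and only finitely many occur.

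The vectors of $V_v$ killed by $\mf n$ form a line, which is the weight space of the lowest weight $\chi_0$. For $\zeta=g\zeta_*$, let $\ell_\zeta$ be the image of this line under $g$. Since $\mf u$ is rational, it meets every simple factor of $\mf g$, so $\chi_0$ is nonzero on every factor. It follows that all coefficients of $\chi_0$ in the basis of simple roots are nonzero.

\begin{lemma}\label{L:parabolic}
Suppose that $r\le2$ and $T\ge1$. If $v$ is parabolic, $\|v\|\le e^T$ and $\dist(v,\ell_\zeta)\ge e^{-T}$, then $v$ is $CT$-pinned at $\zeta$.
\end{lemma}

\begin{proof}
Translating by $K$, we may take $\zeta=\zeta_*$. Write $\ell=\ell_{\zeta_*}$. For nonzero $z\in V_v$, the span $E$ of $U_1^{-1}z$ is an $\mf n$-module. By Engel's theorem it contains $\ell$. Hence $\|\cdot\|_{\zeta,\chi_0}$ is a norm.

If $z\notin\ell$, Engel's theorem for $E/\ell$ gives $z'\in E\setminus\ell$ with $\mf nz'\subseteq\ell$. Since $\mf nz'\ne0$, some simple root $\beta$ has $\mf g_{-\beta}z'=\ell$. Then $z'$ has a nonzero component of weight $\chi_0+\beta$. Hence the sum of the seminorms $\|\cdot\|_{\zeta,\chi_0+\beta}$ over simple $\beta$ defines a norm on $V_v/\ell$.

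By equivalence of norms, both $\|v\|_{\zeta,\chi_0}$ and some $\|v\|_{\zeta,\chi_0+\beta}$ are at least $ce^{-T}$. If $r=1$ then $\chi_0$ spans $\mf a^*$. If $r=2$ then $\chi_0$ is not proportional to $\beta$, so $\chi_0$ and $\chi_0+\beta$ span.
\end{proof}

\section{A bound for Poincar\'e series}

For a reductive vector $w$, put
\[
\Gamma(w,T)=\{g\in\Gamma\ :\ \|g^{-1}w\|\le e^T\}.
\]
For a parabolic vector $w$, put $V=V_w$. Let $\Psi_g\in\End(V)$ be $g^{-1}$ followed by orthogonal projection to $(g^{-1}w)^\perp$, and put
\[
\Gamma(w,T)=\{g\in\Gamma\ :\ \|g^{-1}w\|\le e^T,\quad \|g^{-1}\|_V\le e^T\|\Psi_g\|\}.
\]
Parabolic vectors exist only when (a) fails, so whenever they appear we have $r\le2$.

\begin{proposition}\label{P:series}
Let $w$ be a reductive vector in a fixed representation $V$, or a parabolic vector. Then for all $T\ge1$
\[
\mc P(\Gamma(w,T))\le CT^r,
\]
where $C$ does not depend on $w$.
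\end{proposition}

\subsection{Markers}

\begin{lemma}\label{L:markers}
There are a finite set $F\subset\Gamma$, a compact set $U_2\subset U$, a neighborhood $O$ of $\alpha^+$ and $c>0$ with the following properties.
\begin{enumerate}
\item For each flag $\zeta$ and each $g\in\Gamma$, some $s\in F$ satisfies $\|\phi_\zeta\circ sg\|\ge c\|g\|_W$. In the parabolic case, given $\Psi\in\End(V)$, we can also require $\|\Psi s^{-1}e\|\ge c\|\Psi\|$ for a unit vector $e\in\ell_\zeta$.
\item For each $k\in K$ and $v\in V$, there is $t\in F$ such that for all $\eta\in O$ we have $t\eta=ku\xi_*$, where $u\in U_2$ and
\[
\|(u^{-1}k^{-1}v)_\chi\|\ge c\|v\|_{k\zeta_*,\chi}\qquad\text{for all weights }\chi .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider the compact space of triples $(\zeta,E,\Psi)$, where $E\in\End(W)$ and $\Psi\in\End(V)$ have norm one. By irreducibility, each of the conditions $\phi_\zeta\circ sE\ne0$ and $\Psi s^{-1}\ell_\zeta\neq0$ defines a nonempty Zariski open set of $s$. So some $s\in\Gamma$ satisfies both. The same $s$ works, with a uniform lower bound, on a neighborhood of the triple. Take a finite subcover. In the reductive case, omit $\Psi$.

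(2) For each $\chi$, the maps $u\mapsto(u^{-1}z)_\chi$ with $z\in V$ form a finite dimensional space of polynomial maps on $U$. Give it the supremum norm on $U_1$. Consider the compact space of tuples $(k,(f_\chi))$, where $k\in K$ and each $f_\chi$ has norm one. For a given tuple, the condition
\[
t\alpha^+=ku\xi_*\quad\text{for some }u\in U\text{ with all }f_\chi(u)\neq0
\]
defines a nonempty Zariski open set of $t$, which meets $\Gamma$. The condition persists, with uniform bounds, when the tuple and $\alpha^+$ are perturbed. Take a finite subcover, and apply the result to the normalizations of the nonzero maps $u\mapsto(u^{-1}k^{-1}v)_\chi$.
\end{proof}

\subsection{Proof of Proposition \ref{P:series}}

Write $X=\Gamma(w,T)$. We build a map $X^m\to\Gamma$ for every $m$, and bound its fibers.

\subsubsection*{Constants}
There is $c_1>0$ such that, in Lemma \ref{L:markers}(2), the flag $\zeta=k\zeta_*$ satisfies
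\[
\langle\zeta,t\eta\rangle\ge c_1\quad(\eta\in O),\qquad \langle t^{-1}\zeta,\alpha^+\rangle\ge c_1 .
\]
By \eqref{E:transverse} there is $c_2>0$ such that, whenever $s$ is given by Lemma \ref{L:markers}(1) for $\zeta'$ and $g$,
\begin{equation}\label{E:inherit}
\langle (sg)^{-1}\zeta',\xi\rangle\ge c_1\quad\Longrightarrow\quad\langle\zeta',sg\xi\rangle\ge c_2 .
\end{equation}
Choose a neighborhood $O'$ of $\alpha^-$ so small that $\zeta'\in O'$ and $\langle\zeta',\xi\rangle\ge c_2$ imply $\langle\alpha^-,\xi\rangle\ge c_2/2$. Then fix $q$ so large that
\[
\alpha^q\{\xi:\langle\alpha^-,\xi\rangle\ge c_2/2\}\subseteq O,\qquad
\alpha^{-q}\{\zeta:\langle\zeta,\alpha^+\rangle\ge c_1\}\subseteq O'.
\]

\subsubsection*{The product}
Given $g_1,\dots,g_m\in X$, we define $y_0=1$ and
\[
x_i=y_{i-1}s_ig_i,\qquad y_i=x_it_i\alpha^q ,
\]
where the markers are chosen from left to right as follows. Choose $s_i$ by Lemma \ref{L:markers}(1) for the flag $\zeta_{i-1}'=y_{i-1}^{-1}\alpha^-$ and the element $g_i$, with $\Psi=\Psi_{g_i}$ in the parabolic case. Write
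\[
\zeta_i=x_i^{-1}\alpha^-=k_i\zeta_*,\qquad v_i=g_i^{-1}w .
\]
Choose $t_i$ by Lemma \ref{L:markers}(2) for $k_i$ and $v_i$. The product is $z=y_m$, and $|z|\le\sum_i|g_i|+Cm$.

Each $v_i$ is $CT$-pinned at $\zeta_i$. In the reductive case this is Lemma \ref{L:reductive}. In the parabolic case, let $e$ be a unit vector of $\ell_{\zeta'_{i-1}}$. Then $\ell_{\zeta_i}$ is spanned by $g_i^{-1}s_i^{-1}e$, and the sine of its angle with $v_i$ is
\[
\frac{\|\Psi_{g_i}s_i^{-1}e\|}{\|g_i^{-1}s_i^{-1}e\|}\ge c\,\frac{\|\Psi_{g_i}\|}{\|g_i^{-1}\|_V}\ge ce^{-T}.
\]
Since $v_i$ is a nonzero integer vector, Lemma \ref{L:parabolic} applies.

\subsubsection*{The junctions lie near a flat}
By the choice of $q$, all the flags $\zeta_i'$ lie in $O'$. Put $\xi=z\alpha^+$ and $\eta_i=t_i^{-1}x_i^{-1}\xi$. We claim that $\eta_i\in O$ for all $i$. Indeed $\eta_m=\alpha^+$. If $\eta_i\in O$, then $\langle\zeta_i,t_i\eta_i\rangle\ge c_1$, so \eqref{E:inherit} gives $\langle\zeta'_{i-1},s_ig_it_i\eta_i\rangle\ge c_2$. Hence $\eta_{i-1}=\alpha^qs_ig_it_i\eta_i$ lies in $O$.

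Consequently $x_i^{-1}\xi=k_iu_i\xi_*$, with $u_i\in U_2$ as in Lemma \ref{L:markers}(2). So $x_ik_iu_i$ maps $(\zeta_*,\xi_*)$ to $(\alpha^-,\xi)$. Fix one element $b\in G$ which does this, depending only on $z$. Then
\begin{equation}\label{E:flat}
x_ik_iu_i\in bM\exp(a_i)\qquad\text{for some }a_i\in\mf a .
\end{equation}

\subsubsection*{The fibers}
Suppose that we know $z$, $y_{i-1}$ and $s_i$. Then we know the vector $w_i=b^{-1}y_{i-1}s_iw=b^{-1}x_iv_i$. By \eqref{E:flat},
\[
\|(u_i^{-1}k_i^{-1}v_i)_\chi\|=e^{-\chi(a_i)}\|(w_i)_\chi\| .
\]
Since $v_i$ is pinned, and by the choice of $t_i$, the left side lies in $[e^{-CT},e^{CT}]$ for all $\chi$ in some spanning set of weights. There are boundedly many such sets, and each confines $a_i$ to a ball of radius $CT$ determined by $w_i$. Since $\Gamma$ is discrete and $KU_2$ is compact, \eqref{E:flat} allows boundedly many $x_i$ for each unit ball of values of $a_i$. So there are at most $CT^r$ possibilities for $x_i$.

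There are $\#F$ possibilities for each of $s_i$ and $t_i$, and these data determine $g_i$ and $y_i$. By induction on $i$, the fibers of $X^m\to\Gamma$ have at most $(CT^r)^m$ elements. Therefore, for $h<\sigma\le h+1$,
\[
\Big(\sum_{g\in X}e^{-\sigma|g|}\Big)^m\le (CT^r)^m\sum_{z\in\Gamma}e^{-\sigma|z|}.
\]
The last sum is finite. Take $m$-th roots, let $m\to\infty$, and then let $\sigma\to h$. \qed

\begin{corollary}\label{C:ball}
For $n\ge1$ we have $\mc P(B_n)\le Cn^r$. In particular $\#S_n\le Cn^re^{hn}$.
\end{corollary}

\begin{proof}
Let $G$ act on $M_d(\R)$ by left multiplication. The identity matrix $w$ is reductive, and $B_n\subseteq\Gamma(w,Cn)$.
\end{proof}

\section{Cosets of subgroups}

In this section we prove a weak form of Theorem \ref{T:gap}.

\begin{proposition}\label{P:stretched}
There are $\delta\in(0,1)$ and $N_0$ such that
\[
\#(x\Lambda\cap S_N)\le \exp(hN-N^\delta)
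\]
for all $N\ge N_0$, all $x\in\Gamma$ and all subgroups $\Lambda\le\Gamma$ which are not Zariski dense.
\end{proposition}

\subsection{Cutting geodesics into blocks}

Let $X\subseteq S_N$ satisfy $\#X\ge e^{hN-\Delta}$. A \emph{position} is a pair $(g,i)$ with $g\in X$ and $0\le i\le N$.

Suppose that every $p\in\Gamma$ comes with two sets $Y_0(p),Y_1(p)\subseteq\Gamma$ such that $\mc P(Y_e(p))\le Z_e$. Suppose that every position with $i<N$ comes with a \emph{type} $e=e(g,i)\in\{0,1\}$ and a nonempty set of integers $I(g,i)\subseteq(i,N]$, such that
\[
g_{[i,i']}\in Y_e(g_{[0,i]})\qquad\text{for all }i'\in I(g,i).
\]
Choose $g\in X$ uniformly. Starting from $i_0=0$, choose $i_{j+1}$ uniformly in $I(g,i_j)$, until $N$ is reached. We call the $i_j$ the \emph{cuts}.

\begin{lemma}\label{L:entropy}
With the sum taken over the cuts $i_j<N$, we have
\[
\mathbb E\sum_j\log\frac{\#I(g,i_j)}{2Z_{e(g,i_j)}}\le\Delta .
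\]
\end{lemma}

\begin{proof}
The sequence of blocks $b_{j+1}=g_{[i_j,i_{j+1}]}$ determines $g$ and the cuts. Its probability is $P=(\#X)^{-1}\prod_j\#I(g,i_j)^{-1}$. Define
\[
\pi(b\mid p)=\sum_{e=0,1}\frac{e^{-h|b|}}{2Z_e}\mathbf 1_{Y_e(p)}(b),\qquad Q=\prod_j\pi(b_j\mid b_1\cdots b_{j-1}).
\]
Since $\sum_b\pi(b\mid p)\le1$, the sum of $Q$ over all sequences of nontrivial blocks of total length $N$ is at most $1$. Jensen's inequality gives $\mathbb E\log(Q/P)\le0$. Now use $Q\ge e^{-hN}\prod_j(2Z_{e(g,i_j)})^{-1}$.
\end{proof}

\begin{lemma}\label{L:rare}
Let $2\le m\le N$, and suppose that each $p\in\Gamma$ comes with a set $Y(p)\subseteq S_m$ of at most $e^{hm/2}$ elements. Then the proportion of positions with $i\le N-m$ and $g_{[i,i+m]}\in Y(g_{[0,i]})$ is at most
\[
C\Big(\frac\Delta N+\frac{\log m}m\Big).
\]
\end{lemma}

\begin{proof}
Fix a residue class modulo $m$, and cut at the integers in that class and at $0$ and $N$. Give type $1$ to the positions in the statement. Take $Y_1=Y$ with $Z_1=e^{-hm/2}$, and $Y_0=B_m$ with $Z_0=Cm^r$ from Corollary \ref{C:ball}. By Lemma \ref{L:entropy}, the expected number of cuts of type $1$ in the class is at most $\frac Cm(\Delta+\frac Nm\log m)$. Sum over the $m$ classes.
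\end{proof}

\subsection{From algebras to vectors}

Call a unital subalgebra $\mc A\subseteq\End(\mf g_\Q)$ \emph{admissible} if it preserves a proper nonzero subspace and contains $\Ad\gamma$ for some $\gamma\in\Gamma$ which is not central in $\G$.

\begin{lemma}\label{L:vector}
To each admissible $\mc A$ one can attach a vector $w(\mc A)$, defined up to sign, which is either a reductive vector of $\bigwedge^*\End(\mf g)$ or a parabolic vector. The assignment is equivariant for conjugation by $\Gamma$. If $\mc A$ has size at most $R\ge1$, then $\|w(\mc A)\|\le CR^C$.
\end{lemma}

\begin{proof}
Let $w_0$ be a generator of the top exterior power of $\mc A\cap\End(\mf g_\Z)$, and let $\mf h\subseteq\mf g$ be its annihilator. Suppose that $\mf h=\mf g$. Then $\G$ normalizes $\mc A\otimes\C$, so $\{g:\Ad g\in\mc A\otimes\C\}$ is a noncentral normal $\Q$-subgroup, and hence is all of $\G$. The subspace preserved by $\mc A$ would then be an ideal of $\mf g_\Q$, which is impossible. So $\mf h\ne\mf g$.

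If $\mf h\cap\mf h^\perp=0$, take $w(\mc A)=w_0$. Otherwise, apply (F2) to the unipotent radical of the stabilizer of $w_0$, and take the resulting parabolic vector. By (F1), this involves boundedly many normalizers, complements and intersections in $\mf g$. The bound follows from Section \ref{S:rational}.
\end{proof}

\subsection{Proof of Proposition \ref{P:stretched}}

We first fix constants. By \eqref{E:few} there is $\kappa>0$ such that, for large $L$, at most $e^{hL/2}$ elements $b\in\Gamma$ have $\|b^{-1}\|_V<e^{\kappa L}$ for one of the representations $V$ generated by parabolic vectors. Call these elements \emph{slow}. Let $C_1\ge e$ bound the norms of the generators in these representations. Put
\[
\lambda=\frac13\min\Big(1,\frac{\kappa}{2\log C_1}\Big),\qquad
\epsilon=\frac{\lambda^2}{24(r+2)},\qquad \epsilon_0=\frac{\lambda\epsilon}5 .
\]
Choose an integer $J\ge2(\dim\mf g)^2/\epsilon_0$, and let $\delta=\frac18(2r)^{-J}$.

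Suppose that $N$ is large and that $\#(x\Lambda\cap S_N)>e^{hN-E}$, where $E=N^\delta$. By (F3), $\Lambda$ is infinite. All estimates below are uniform in $x$ and $\Lambda$.

\subsubsection*{Step 1: few states}
For $g\in x\Lambda\cap S_N$, define the \emph{state} at time $i$ by
\[
\theta_i=g_{[0,i]}^{-1}x\Lambda=g_{[i,N]}\Lambda\in\Gamma/\Lambda .
\]
Let $\mc R_i$ be the set of cosets containing at least $e^{h(N-i)-2E}$ elements of $S_{N-i}$. By Corollary \ref{C:ball}, $\#\mc R_i\le CN^re^{2E}$, and at most $CN^re^{hN-2E}$ elements $g$ have $\theta_i\notin\mc R_i$. Discard these elements, for every $i$. We are left with a set $X$ such that $\#X\ge e^{hN-2E}$ and all states lie in a set $\mc R$ with $\#\mc R\le e^{3E}$. We will use the lemmas above with $\Delta=2E$.

\subsubsection*{Step 2: a stable scale}
For $\theta\in\Gamma/\Lambda$, let $\Lambda_\theta$ be its stabilizer. Let $\mc A_\ell(\theta)$ be the unital algebra generated by $\Ad(\Lambda_\theta\cap B_\ell)$. It is spanned by products of at most $(\dim\mf g)^2$ of these generators, so it has size at most $e^{C\ell}$.

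Put $\ell_0=\lceil E^2\rceil$ and $\ell_{j+1}=\ell_j^{2r}$. Then $\ell_J\le\sqrt N$. At each position, the chain $\mc A_{\ell_0}(\theta_i)\subseteq\dots\subseteq\mc A_{\ell_J}(\theta_i)$ has at most $(\dim\mf g)^2$ strict inclusions. So there is $j<J$ such that $\mc A_{\ell_j}(\theta_i)=\mc A_{\ell_{j+1}}(\theta_i)$ outside a proportion $\epsilon_0/2$ of the positions. Write
\[
\ell=\ell_j,\qquad L=\lfloor\ell_{j+1}/4\rfloor .
\]
Call a position \emph{stable} if this equality holds and $\Lambda_{\theta_i}\cap B_\ell$ contains a noncentral element.

Suppose that $\Lambda_\theta\cap B_\ell$ is central, and let $m=\lfloor\ell/2\rfloor$. For each $\theta'$, boundedly many $b\in S_m$ satisfy $b^{-1}\theta=\theta'$, since the ratio of two of them lies in $\Lambda_\theta\cap B_\ell$. So at most $Ce^{3E}\le e^{hm/2}$ blocks of length $m$ lead from $\theta$ to $\mc R$. By Lemma \ref{L:rare}, the proportion of positions with such a state tends to zero as $N\to\infty$. Hence the proportion of unstable positions is at most $\epsilon_0$.

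At a stable position $\mc A_\ell(\theta_i)$ is admissible, by (F3). Put $w_i=w(\mc A_\ell(\theta_i))$. This vector depends only on $g_{[0,i]}$, and $\|w_i\|\le e^{C\ell}$.

Let $i$ and $i+n$ be stable for the same $g$, with $0\le n\le L$, and write $b_n=g_{[i,i+n]}$. Since $\ell+2L\le\ell_{j+1}$, conjugation by $b_n^{-1}$ maps $\mc A_\ell(\theta_i)$ into $\mc A_{\ell_{j+1}}(\theta_{i+n})=\mc A_\ell(\theta_{i+n})$. The symmetric statement also holds, so the two algebras are conjugate by $b_n$. Therefore
\begin{equation}\label{E:short}
\|b_n^{-1}w_i\|=\|w_{i+n}\|\le e^{C\ell}.
\end{equation}

\subsubsection*{Step 3: many blocks}
Call a position $(g,i)$ \emph{good} if:
\begin{itemize}
\item $i\le N-L$, and both $i$ and $i+L$ are stable;
\item $b_L=g_{[i,i+L]}$ is not slow;
\item at most $\lambda L$ of the positions $i+1,\dots,i+L$ are unstable.
\end{itemize}
By Lemma \ref{L:rare} and Markov's inequality, the proportion of positions which are not good is at most $2\epsilon_0+\epsilon_0/\lambda+o(1)$. This is less than $\epsilon$ for large $N$.

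We claim that, with $T=C\ell$ for a suitable $C$, every good position satisfies
\begin{equation}\label{E:many}
\#\{n\ :\ \lambda L\le n\le L,\quad b_n\in\Gamma(w_i,T)\}\ge\lambda L .
\end{equation}
If $w_i$ is reductive, this follows from \eqref{E:short} and $\lambda\le1/3$.

Suppose that $w_i$ is parabolic. Put $V=V_{w_i}$, $v_n=b_n^{-1}w_i$ and $\Psi_n=\Psi_{b_n}$. For a unit vector $f\in V$, write $b_n^{-1}f=\Psi_nf+\mu_nv_n$. Apply the inverse of the next letter, and recall that $v_{n+1}$ is a nonzero integer vector. This gives
\[
\|\Psi_{n+1}\|\le C_1\|\Psi_n\|,\qquad|\mu_{n+1}-\mu_n|\le C\|\Psi_n\| .
\]
Also $\|\Psi_0\|=1$ and $|\mu_0|\le C$. Hence
\begin{equation}\label{E:triangular}
\|b_n^{-1}\|_V\le C(n+1)\,\|v_n\|\max_{n'\le n}\|\Psi_{n'}\| .
\end{equation}
For $n=L$, the left side is at least $e^{\kappa L}$, while $\|v_L\|\le e^{C\ell}$ and $\ell=O(\sqrt L)$. So $\max_{n\le L}\|\Psi_n\|\ge e^{\kappa L/2}$.

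Call $n\ge1$ a \emph{record} if $\|\Psi_n\|$ exceeds all earlier values. A record multiplies the running maximum by at most $C_1$, so there are at least $3\lambda L$ records in $[1,L]$. At least $\lambda L$ of them satisfy $n\ge\lambda L$ and have $i+n$ stable. For these, \eqref{E:short} and \eqref{E:triangular} give $\|b_n^{-1}\|_V\le e^{C\ell}\|\Psi_n\|$, because $L\le\ell^{2r}$. This proves \eqref{E:many}.

\subsubsection*{Step 4: the contradiction}
Give good positions type $1$, and let $I(g,i)$ consist of the $i+n$ with $n$ as in \eqref{E:many}. Take $Y_1(g_{[0,i]})=\Gamma(w_i,T)$, or the empty set when $w_i$ is undefined. Proposition \ref{P:series} allows $Z_1=C\ell^r\le C\sqrt L$.

Give all other positions type $0$, with $Y_0=B_L$ and $Z_0=CL^r$. For these, let $I(g,i)$ be the set of integers in $[i+\lambda L,i+L]$ if $i\le N-L$, and let $I(g,i)=\{N\}$ otherwise.

Except possibly for the last one, each block has length between $\lambda L$ and $L$, and its end is chosen among at least $\lambda L$ options. Fix $g$ and $0<i\le N-L$. At most $2/\lambda$ cuts lie in $[i-L,i)$, so $i$ is a cut with probability at most $2/(\lambda^2L)$. Therefore the number $k_0$ of cuts of type $0$ satisfies
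\[
\mathbb E\,k_0\le\frac{2\epsilon(N+1)}{\lambda^2L}+2\le\frac{3\epsilon N}{\lambda^2L}=\frac{N}{8(r+2)L}.
\]
There are at least $N/L$ cuts before $N$. For large $N$, a cut of type $1$ contributes at least $\frac14\log L$ to the sum in Lemma \ref{L:entropy}, and a cut of type $0$ at least $-(r+1)\log L$. Thus
\[
2N^\delta\ \ge\ \Big(\frac N{4L}-(r+2)\,\mathbb E\,k_0\Big)\log L\ \ge\ \frac N{8L}\log L .
\]
This is impossible for large $N$, since $L\le\sqrt N$ and $\delta<1/2$. \qed

\section{Subvarieties and exponential decay}

\subsection{From cosets to subvarieties}

We will apply the next proposition twice, with different exponents.

\begin{proposition}\label{P:linear}
Let $0<\delta\le1$. Suppose that $\#(x\Lambda\cap S_n)\le C\exp(hn-cn^\delta)$ for all $n$, all $x$, and all $\Lambda$ which are not Zariski dense. Let $\rho$ be a representation of $\G$, and let $\mc E$ be the complex span of $\rho(\Gamma)$. Then there are $C',c'>0$ such that every proper subspace $\mc L\subset\mc E$ satisfies
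\[
\nu_n(\mc L):=\#\{g\in S_n\ :\ \rho(g)\in\mc L\}\le C'\exp(hn-c'n^\delta).
\]
\end{proposition}

\begin{proof}
We induct on $\dim\mc L$, the case $\mc L=0$ being trivial. Adjust $C$ and $c$ so that the bound in the hypothesis also holds for all subspaces of smaller dimension. Let $n$ be large, and put $m=\lfloor n/2\rfloor$ and $E=cm^\delta/3$.

Call a subspace $\mc L'\subset\mc E$ of dimension $\dim\mc L$ \emph{rich} if $\nu_m(\mc L')\ge e^{hm-E}$. Put $Q=\lceil2e^{E-hm}\#S_m\rceil$, so that $Q\le Cm^re^E$. Distinct rich subspaces meet in a subspace of smaller dimension. If there were $Q$ of them, inclusion--exclusion would give
\[
\#S_m\ge Qe^{hm-E}-CQ^2e^{hm-3E}\ge\tfrac34Qe^{hm-E}>\#S_m .
\]
So there are fewer than $Q$.

Let $\Lambda=\{\gamma\in\Gamma:\rho(\gamma)\mc L=\mc L\}$. If $\Lambda$ is Zariski dense, then $\mc L$ is a proper left ideal of $\mc E$. It contains no invertible element, so $\nu_n(\mc L)=0$. Otherwise, for each $\mc L'$ the elements $p$ with $\rho(p)^{-1}\mc L=\mc L'$, if there are any, form a coset of a conjugate of $\Lambda$. Separating rich translates from the others, we get
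\[
\nu_n(\mc L)\le\sum_{p\in S_{n-m}}\nu_m(\rho(p)^{-1}\mc L)
\le\#S_{n-m}\,e^{hm-E}+Q\cdot Ce^{h(n-m)-3E}\,\#S_m .
\]
By Corollary \ref{C:ball} this is at most $Cn^{2r}e^{hn-E}$, as required.
\end{proof}

\subsection{Expansion of real vectors}

Let $\rho$ be a nontrivial irreducible $\Q$-subrepresentation of $\bigwedge^*\mf g_\Q$, acting on a space $V$. Decompose $V\otimes\R=V_1\oplus\dots\oplus V_k$ into irreducible real representations, and put
\[
\Phi(f)=\prod_{j=1}^k\|f_j\| .
\]
A nonzero rational vector $f$ generates $V\otimes\R$ under $\Gamma$, so it has $\Phi(f)>0$.

\begin{proposition}\label{P:moment}
There are $t,c,C>0$ such that, whenever $\Phi(f)>0$,
\[
\sum_{g\in S_n}\Phi(g^{-1}f)^{-t}\le Ce^{(h-c)n}\,\Phi(f)^{-t}.
\]
\end{proposition}

\begin{proof}
Let $\delta$ be as in Proposition \ref{P:stretched}, so that Proposition \ref{P:linear} holds with this exponent. Let $\mc E_\R$ be the real span of $\rho(\Gamma)$. We may assume that every $f_j$ is a unit vector. By irreducibility and compactness, every unit vector of $V_j$ has the form $Af_j$, with $A\in\mc E_\R$ and $\|A\|\le C$.

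Fix $j$, an element $q\in\Gamma$ and a large integer $m$. Consider
\[
Y=\{p\in S_m\ :\ \|q^{-1}p^{-1}f_j\|\le e^{-C_2m}\|q^{-1}\|_{V_j}\}.
\]
We claim that $\rho(Y^{-1})$ does not span $\mc E_\R$, if the constant $C_2$ is large enough. Otherwise it contains a basis made of integer matrices of norm at most $e^{Cm}$. By Cramer's rule, each $A\in\mc E_\R$ of bounded norm has coordinates at most $e^{Cm}$ in this basis. Choosing $A$ so that $Af_j$ realizes the norm of $q^{-1}$ on $V_j$, we get $1\le e^{(C-C_2)m}$. This is false for $C_2>C$. Proposition \ref{P:linear} now gives $\#Y\le C\exp(hm-cm^\delta)$, uniformly in $q$ and $f$.

Let $L$ be large and $m=\lfloor\epsilon L\rfloor$, with $\epsilon>0$ to be chosen. Write each $g\in S_L$ as $pq$, with $p\in S_m$ and $q\in S_{L-m}$. Sum the bound on $\#Y$ over $q$ and $j$, using Corollary \ref{C:ball}. Outside a set of at most $CL^r\exp(hL-cm^\delta)$ elements $g$, we obtain
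\[
\Phi(g^{-1}f)\ge e^{-Cm}\prod_j\|g^{-1}\|_{V_j}.
\]
Each factor on the right is at least $1$, since $g$ has determinant one on $V_j$. By \eqref{E:few} there is $\kappa'>0$ such that their product is at least $e^{2\kappa'L}$, outside a set of $e^{hL/2}$ elements. Fix $\epsilon$ with $C\epsilon<\kappa'$. Then there is $c_3>0$ such that, for large $L$,
\[
\Phi(g^{-1}f)\ge e^{\kappa'L}\quad\text{for all but }\exp(hL-c_3L^\delta)\text{ elements }g\in S_L .
\]
Every $g\in S_L$ satisfies $\Phi(g^{-1}f)\ge e^{-C_3L}$ for some constant $C_3$. Take $t=c_3L^{\delta-1}/(2C_3)$. Then
\[
e^{-hL}\sum_{g\in S_L}\Phi(g^{-1}f)^{-t}\le CL^re^{-t\kappa'L}+e^{-c_3L^\delta/2}.
\]
Since $tL$ is a positive multiple of $L^\delta$, we can fix $L$, independently of $f$, so that the right side is at most $1/2$.

Finally $S_{n+L}\subseteq S_nS_L$. Applying the last inequality to each vector $p^{-1}f$ gives
\[
\sum_{g\in S_{n+L}}\Phi(g^{-1}f)^{-t}\le\tfrac12e^{hL}\sum_{p\in S_n}\Phi(p^{-1}f)^{-t}.
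\]
The proposition follows by iteration.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{T:gap}]
By (F3) we may assume that $\Lambda$ is infinite and preserves a proper nonzero rational subspace $\mf h\subset\mf g$. A generator of the top exterior power of $\mf h\cap\mf g_\Z$ is fixed by $\Lambda$ up to sign. It is not fixed by $\G$, as $\mf h$ is not an ideal. In a fixed decomposition of $\bigwedge^*\mf g_\Q$ into irreducibles, it therefore has a nonzero component $f$ in some nontrivial summand. Every $g\in x\Lambda$ satisfies $gf=\pm xf$.

If $\Phi(xf)\ge\Phi(f)$, apply Proposition \ref{P:moment} to $xf$. Each $g\in x\Lambda\cap S_n$ contributes $\Phi(f)^{-t}\ge\Phi(xf)^{-t}$ to the sum, and the bound follows. If $\Phi(xf)<\Phi(f)$, apply it to $f$ and to the inverses of these elements. Only finitely many summands occur, so the constants are uniform.
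\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\rho$ be the sum of the tensor powers of $\C^d$ of degree at most $D$. The polynomial $f$ is a linear function of $\rho(g)$, and by Zariski density this function does not vanish on $\mc E$. By Theorem \ref{T:gap}, Proposition \ref{P:linear} applies with $\delta=1$. Conclude using $\#S_n\ge e^{hn}$.
\end{proof}

\section{Applications}\label{S:apps}

\begin{proof}[Proof of Theorem \ref{T:SL3}]
The group $\SL_3$ has real rank two. A monic integer cubic with constant term $-1$ is reducible over $\Q$ exactly when $1$ or $-1$ is a root. Apply Theorem \ref{T:main} to $f(g)=\det(g^2-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:lattices}]
By the arithmeticity theorem \cite[Chapter IX]{Mar}, $\Gamma$ is an arithmetic subgroup of $\G(\Q)$ for some $\Q$-simple adjoint group $\G$. The identity component of $\G(\R)$ is the given Lie group times a compact group. After a change of basis in the adjoint representation, $\Gamma\le\G(\Z)$. It is Zariski dense by Borel's density theorem, and our assumptions give (a) or (b).

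Regular semisimple elements form a nonempty Zariski open set, so they are exponentially generic. The trace is not constant on $\G$. Apply Theorem \ref{T:main} to $\tr g-m$ for each integer $|m|\le e^{cn/2}$, where $c$ is the constant for $D=1$. We find that $|\tr g|>e^{cn/2}$ is exponentially generic. The spectral radius of $g$ is at least $|\tr g|/d$, and $\tau(g)$ is bounded below by a constant times its logarithm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:pairs}]
First let $f(g,g')$ be a polynomial which does not vanish identically on $\G\times\G$. Choose $g'_0$ with $f(\cdot,g'_0)\not\equiv0$. By Theorem \ref{T:main}, an exponentially generic $g$ has $f(g,g_0')\ne0$. For each such $g$, the same theorem applies to $f(g,\cdot)$ with uniform constants. So $f\ne0$ is exponentially generic for pairs.

It remains to place the pairs which generate a non-dense subgroup in a proper subvariety. If the subgroup is finite, then $g^e=1$ for a fixed $e\ge1$, by (F3). If it is infinite, then by (F3) the algebra generated by $\Ad g$ and $\Ad g'$ is smaller than the span of $\Ad\G$. This is a Zariski closed condition, since that algebra is spanned by words of length at most $(\dim\mf g)^2$. It is a proper condition, since $\G(\C)$ has a dense subgroup with two generators \cite{Kur}.
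\end{proof}

\begin{thebibliography}{99}

\bibitem{AMS} H. Abels, G. Margulis and G. Soifer, \emph{Semigroups containing proximal linear maps}, Israel J. Math. 91 (1995).

\bibitem{AMV} Y. Antol\'in, A. Martino and E. Ventura, \emph{Degree of commutativity of infinite groups}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem{Aoun} R. Aoun, \emph{Transience of algebraic varieties in linear groups: applications to generic Zariski density}, Ann. Inst. Fourier 63 (2013).

\bibitem{Ben} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997).

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem{BT} A. Borel and J. Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I}, Invent. Math. 12 (1971).

\bibitem{BG} J. Bourgain and A. Gamburd, \emph{A spectral gap theorem in $\mathrm{SU}(d)$}, J. Eur. Math. Soc. 14 (2012).

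\bibitem{CS} S. Cantrell and C. Sert, \emph{Counting and boundary limit theorems for representations of Gromov-hyperbolic groups}, arXiv:2201.00737.

\bibitem{Choi} I. Choi, \emph{Acylindrically hyperbolic groups and counting problems}, arXiv:2504.20985.

\bibitem{DOP} F. Dal'Bo, J.-P. Otal and M. Peign\'e, \emph{S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis}, Israel J. Math. 118 (2000).

\bibitem{DY} L. Ding and W. Yang, \emph{Growth gaps and exponential genericity in acylindrically hyperbolic groups}, arXiv:2607.25578.

\bibitem{EM} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random walks and geometry, de Gruyter, 2004.

\bibitem{GTT1} I. Gekhtman, S. J. Taylor and G. Tiozzo, \emph{Counting loxodromics for hyperbolic actions}, J. Topol. 11 (2018).

\bibitem{GTT2} I. Gekhtman, S. J. Taylor and G. Tiozzo, \emph{Central limit theorems for counting measures in coarse negative curvature}, Compos. Math. 158 (2022); arXiv:2004.13084.

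\bibitem{GN} A. Gorodnik and A. Nevo, \emph{Splitting fields of elements in arithmetic groups}, Math. Res. Lett. 18 (2011).

\bibitem{Hae} T. Haettel, \emph{Hyperbolic rigidity of higher rank lattices}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem{Kur} M. Kuranishi, \emph{On everywhere dense imbedding of free groups in Lie groups}, Nagoya Math. J. 2 (1951).

\bibitem{LP} M. Larsen and R. Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. 24 (2011).

\bibitem{Mar} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{Qui} J.-F. Quint, \emph{Divergence exponentielle des sous-groupes discrets en rang sup\'erieur}, Comment. Math. Helv. 77 (2002).

\bibitem{Riv} I. Rivin, \emph{Walks on groups, counting reducible matrices, polynomials, and surface and free group automorphisms}, Duke Math. J. 142 (2008).

\bibitem{Yang} W. Yang, \emph{Genericity of contracting elements in groups}, Math. Ann. 376 (2020).

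\end{thebibliography}

\end{document}
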